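\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}
\usepackage{mathptmx}

\title[A comparison of log discrepancies]
{On a comparison of log discrepancies \\ in a singular ambient space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bA}{{\mathbb A}}
\newcommand{\bG}{{\mathbb G}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cI}{{\mathcal I}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\fm}{{\mathfrak m}}
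\newcommand{\mld}{\operatorname{mld}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}
\begin{abstract}
We compare the log discrepancies of an arbitrary pair with those of its log canonical places over a given log canonical centre. The comparison holds for each valuation separately. It yields a precise inversion of adjunction in every codimension, with no restriction on the singularities of the pair along the centre.
\end{abstract}

\maketitle

\section{Introduction}
Kawakita \cite{K08}, and independently Ein and Musta\c{t}\u{a} \cite{EM09}, proved the equality
\begin{align}\label{eqn:smooth}
\mld_Z(X,\cD_X)=\mld_Z(A,\cI_X^c)
\end{align}
for a normal $\bQ$-Gorenstein subvariety $X$ of codimension $c$ of a smooth variety $A$. Here $\cD_X$ is a weak l.c.i.\ defect $\bQ$-ideal sheaf and $Z$ is a closed proper subset of $X$. Our aim is to extend this comparison in two directions. We replace $(A,\cI_X^c)$ with an arbitrary pair having $X$ as a log canonical (lc for short) centre, and we treat every valuation instead of only those which attain the minimum. The equality (\ref{eqn:smooth}) is false as it stands when $A$ is singular \cite{NS26b}. It is restored by taking account of all the lc places over $X$. The notation is explained in Section \ref{sec:places}.

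\begin{theorem}\label{thm:main}
Let $(A,\Delta)$ be a pair, $X$ an lc centre of it, and $v$ an algebraic valuation of $A$ whose centre meets $X$. Then there exist an lc place $S$ with centre contained in $X$ and an algebraic valuation $u$ of $S$ such that
\begin{align*}
a_u(S,\Delta_S)\le a_v(A,\Delta),\qquad u(\cI\cO_S)\ge v(\cI)\ \text{ for every ideal sheaf $\cI$ on $A$.}
\end{align*}
For every non-empty closed subset $Z$ of $X$ we have
\begin{align}\label{eqn:main}
\mld_Z(A,\Delta)=\min_S\,\mld_Z(S,\Delta_S),
\end{align}
where $S$ runs over the lc places with centre contained in $X$.
\end{theorem}

In the situation of (\ref{eqn:smooth}), the blow-up of $X$ provides one lc place, and it contributes the left-hand side. We define a defect $\cD_{X/A}$ which reduces to $\cD_X$ when $A$ is smooth, and obtain the following.

\begin{corollary}\label{cor:defect}
Let $A$ be a normal $\bQ$-Gorenstein variety, $X\not\subset\Sing A$ a normal $\bQ$-Gorenstein closed subvariety of codimension $c\ge1$, and $Z$ a non-empty closed proper subset of $X$. Then
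\begin{align*}
\mld_Z(A,\cI_X^c)=\min\bigl\{\mld_Z(X,\cD_{X/A}),\ \inf_S\mld_Z(S,\Delta_S)\bigr\},
\end{align*}
where $S$ runs over the lc places of $(A,\cI_X^c)$ centred in the non-klt locus of $(X,\cD_{X/A})$. If $(X,\cD_{X/A})$ is klt at every point of $Z\cap\Sing A$, then $\mld_Z(A,\cI_X^c)=\mld_Z(X,\cD_{X/A})$.
\end{corollary}

Precise inversion of adjunction for a divisor was conjectured by Shokurov and Koll\'ar. It was proved by means of arcs on smooth varieties \cite{EMY03} and on l.c.i.\ varieties \cite{EM04}. Ishii \cite{I13} and de Fernex and Docampo \cite{FD14} removed the hypotheses on $X$ from (\ref{eqn:smooth}), keeping $A$ smooth. Nakamura and Shibata treated klt Cartier divisors on quotients of complete intersections \cite{NS22}, \cite{NS26a} and normal Cartier divisors on fourfolds \cite{NS26c}, and they found counterexamples from dimension five on \cite{NS26b}. The closest result to ours is due to Gongyo, Nakamura and Shibata \cite{GNS26}. They derived the conjecture for dlt pairs from the lower semi-continuity of minimal log discrepancies, and they report that Liu \cite{Li26} did the same for plt pairs. The klt case of Corollary \ref{cor:defect} is close to their theorem. For a minimal lc centre carrying only one lc place, the formula (\ref{eqn:main}) was conjectured by Ambro \cite[Conjecture 4]{A99b}.

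Theorem \ref{thm:main} assumes neither that the pair is dlt nor that $A$ is of klt type, and $X$ need not be normal or minimal. In particular it identifies the term which is missing in the counterexamples. Its first assertion says more than an equality of minima, since one valuation $u$ serves for all ideal sheaves at once, and $v$ need not compute any minimal log discrepancy or be centred in $X$. For a subvariety of a smooth variety, such a domination is implicit in the arguments with arcs in \cite{EMY03}, \cite{EM09}. The theorem does not tell which place $S$ occurs, and Example \ref{exl:NS} shows that $S$ cannot be prescribed.

Our proof relies on lower semi-continuity, which we quote as Theorem \ref{thm:lsc} from the recent preprint \cite{La26} of Landi. A proof has also been announced in \cite{Li26}. The new step is to apply it to the variety defined over a given one by equations $g_i=x_{i1}\cdots x_{im_i}$. These turn the conditions $v(g_i)\ge m_i$ into a condition on the centre alone. Combined with an auxiliary variety from \cite{GNS26}, this shows that the order along a divisor can be raised by one at the cost of at most one in log discrepancy, without lowering other orders. It is the substitute for counting equations in the jet schemes of a smooth variety. The minimal model program then lets us add an lc place to $v$ as many times as we like, and $u$ arises in the limit.

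Section \ref{sec:places} introduces lc places and the defect. Section \ref{sec:review} lists the results on arcs and singularities which we quote. We specialise and add valuations in Section \ref{sec:special}, and prove Theorem \ref{thm:main} and Corollary \ref{cor:defect} in Section \ref{sec:comparison}. The ground field $k$ is algebraically closed of characteristic zero.

\section{Log canonical places and the defect}\label{sec:places}
An \textit{algebraic valuation} of a variety $Y$ is either the trivial valuation of $k(Y)$ or a valuation $v=q\ord_E$, where $q$ is a positive integer and $E$ is a prime divisor on a smooth variety with a birational morphism to $Y$. Its centre $c_Y(v)$ is regarded as a closed subvariety. The trivial valuation has centre $Y$ and log discrepancy zero. Ideal sheaves are coherent, and every valuation takes the value $\infty$ on the zero ideal sheaf.

A \textit{pair} $(A,\Delta)$ consists of a normal variety $A$ and a boundary $\Delta=(B,\cJ^{1/r})$. Here $B$ is an effective $\bQ$-divisor such that $K_A+B$ is $\bQ$-Cartier, and $\cJ^{1/r}$ is a non-zero $\bQ$-ideal sheaf as in \cite{K08}. We omit $B$ or $\cJ$ when it is trivial. Let $\pi\colon\bar A\to A$ be a log resolution with simple normal crossing divisor $\sum_iE_i$, and write $\cJ\cO_{\bar A}=\cO_{\bar A}(-rG)$. Set
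\begin{align*}
K_{\bar A}+\bar\Delta=\pi^*(K_A+B)+G,\qquad\bar\Delta=\sum_i(1-a_i)E_i.
\end{align*}
The log discrepancy $a_v(A,\Delta)$ of $v=q\ord_E$ is $q$ times that of $E$ with respect to $(\bar A,\bar\Delta)$. Since $(\bar A,\sum_iE_i)$ is lc,
\begin{align}\label{eqn:snc}
a_v(A,\Delta)=a_v(\bar A)-v(\bar\Delta)\ge\sum_ia_iv(E_i).
\end{align}
Equality holds when $v$ is monomial with respect to $\sum_iE_i$. The \textit{monomial part} of $v$ is the monomial valuation with weights $v(E_i)$ at the smallest stratum containing $c_{\bar A}(v)$. We define $\mld_Z(A,\Delta)$ as the infimum of $a_v(A,\Delta)$ for $c_A(v)\subset Z$. It is $-\infty$ as soon as a negative value occurs. Otherwise it is attained, because log discrepancies have bounded denominators.

An \textit{lc place} is a prime divisor $S$ over $A$ of log discrepancy zero such that $(A,\Delta)$ is lc at the generic point of $c_A(S)$. Its centre is an \textit{lc centre}. We realise $S$ as one of the $E_i$ and set $\Delta_S:=(\bar\Delta-S)|_S$, which may have negative coefficients. For an algebraic valuation $u$ of $S$, the number $a_u(S,\Delta_S)$ and the subvariety $c_A(u):=\pi(c_S(u))$ do not depend on $\pi$. We define $\mld_Z(S,\Delta_S)$ as the infimum of $a_u(S,\Delta_S)$ for $c_A(u)\subset Z$. The trivial valuation takes part when $c_A(S)\subset Z$, and the infimum of the empty set is $\infty$.

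\begin{lemma}\label{lem:easy}
$\mld_Z(A,\Delta)\le\mld_Z(S,\Delta_S)$ for every lc place $S$ and closed proper subset $Z$ of $A$.
\end{lemma}

\begin{proof}
Choose $\pi$ so that $\pi^{-1}(Z)$ is a union of some $E_i$, and let $c_A(u)\subset Z$. At the smallest stratum containing $c_S(u)$, take the monomial valuation $v$ with weight $1$ on $S$ and weight $u(E_i|_S)$ on $E_i\neq S$. Then $c_A(v)\subset Z$, and $a_v(A,\Delta)=\sum_{E_i\neq S}a_iu(E_i|_S)\le a_u(S,\Delta_S)$ by the inequality (\ref{eqn:snc}) on $S$.
\end{proof}

It is convenient to compute with forms. A \textit{form} on a function field $K$ of dimension $n$ is a formal $r$-th root $\omega$ of a non-zero element of $(\Omega^n_{K/k})^{\otimes r}$. For $v=q\ord_E$ we set $a_v(\omega):=q(1+\ord_E\omega)$. On an open subset of $\bar A$ where $\dv\omega=-\bar\Delta$, these are the log discrepancies of $(A,\Delta)$, and the residue of $\omega$ along an lc place $S$ has divisor $-\Delta_S$. The \textit{Gauss extension} of $v$ to $K(x_1,\ldots,x_N)$ with weights $n_j\in\bZ_{\ge0}$ is given by
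\begin{align*}
\sum_Ic_Ix^I\mapsto\min_I\Bigl(v(c_I)+\sum_jn_jI_j\Bigr).
\end{align*}

\begin{lemma}\label{lem:gauss}
Let $\Omega:=\omega\wedge\bigwedge_jdx_j/x_j$, a form on $L:=K(x_1,\ldots,x_N)$.
\begin{enumerate}
\item If $w$ is an algebraic valuation of $L$, then $v:=w|_K$ is algebraic and $a_w(\Omega)\ge a_v(\omega)$.
\item A Gauss extension $w$ of an algebraic valuation $v$ of $K$ is algebraic, and $a_w(\Omega)=a_v(\omega)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), $v$ has integral values, and it is trivial or divisorial by Abhyankar's inequality and \cite[Lemma 2.45]{KM98}. In both cases, take a smooth model $Y$ of $K$ with a smooth divisor $E$ such that $v=q\ord_E$ and $\dv\omega=(a-1)E$. If $v$ is trivial we take $E=0$ and $q=0$. The valuation $w$ has a centre on $P:=Y\times(\bP^1)^N$. Let $\Sigma$ be the sum of the pull-backs of $E$ and of the toric boundary of $(\bP^1)^N$. Then $a_w(\Omega)=qa+a_w(P,\Sigma)$. The last term is non-negative. It vanishes for a Gauss extension, which is monomial with respect to $\Sigma$ with integral weights.
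\end{proof}

Now let $X\subset A$ be as in Corollary \ref{cor:defect}, and take $r$ such that $rK_A$ and $rK_X$ are Cartier. At the generic point of $X$, the rule $h_1\wedge\cdots\wedge h_c\otimes\sigma\mapsto dh_1\wedge\cdots\wedge dh_c\wedge\sigma$ identifies $\bigwedge^c(\cI_X/\cI_X^2)\otimes\omega_X$ with $\omega_A|_X$. It induces a map
\begin{align*}
\Bigl(\bigwedge\nolimits^c(\cI_X/\cI_X^2)\Bigr)^{\otimes r}\otimes\cO_X(rK_X)\to\cO_A(rK_A)|_X\otimes k(X),
\end{align*}
whose image is $\cD_r\cdot\cO_A(rK_A)|_X$ for a fractional ideal sheaf $\cD_r$.

\begin{definition}
The \textit{defect} of $X$ in $A$ is $\cD_{X/A}:=\cD_r^{1/r}$. We set $a_u(X,\cD_{X/A}):=a_u(X)-u(\cD_r)/r$.
\end{definition}

Suppose that $A$ is smooth and that $h_1,\ldots,h_c$ define a general complete intersection $Y=X\cup C^Y$. By the duality in \cite[Section 2]{K08}, $(h_1\wedge\cdots\wedge h_c)^{\otimes r}$ contributes $\cO_X(-rC^Y|_X)$ to $\cD_r$. Thus $\cD_r$ has the same integral closure as the sum of these sheaves, and $\cD_{X/A}$ is a weak l.c.i.\ defect $\bQ$-ideal sheaf.

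For general $A$, let $T$ be the divisor obtained by blowing up the generic point of $X$. It is an lc place of $(A,\Delta):=(A,\cI_X^c)$.

\begin{proposition}\label{prp:defect}
We have $\mld_Z(T,\Delta_T)=\mld_Z(X,\cD_{X/A})$ for every closed proper subset $Z$ of $X$. If $(X,\cD_{X/A})$ is klt at $x$, then every component of $\Delta_T$ which meets the fibre over $x$ has coefficient less than one.
\end{proposition}

\begin{proof}
The field $k(T)$ is purely transcendental over $k(X)$. Let $\bar u$ be an algebraic valuation of $X$ with valuation ring $R$, and work near its centre. The image of $\cI_X$ in $\cI_X/\cI_X^2\otimes k(X)$ spans a free $R$-module of rank $c$. Choose a basis $h_1,\ldots,h_c$ of it among local generators of $\cI_X$. Let $\theta$ and $\sigma$ be forms whose $r$-th powers generate $\cO_A(rK_A)$ and $\cO_X(rK_X)$. Then
\begin{align*}
dh_1\wedge\cdots\wedge dh_c\wedge\sigma=\delta^{1/r}\theta|_X,\qquad\bar u(\delta)=\bar u(\cD_r).
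\end{align*}

Let $u$ be an algebraic valuation of $T$ extending $\bar u$, and let $h\in\cI_X$ generate $\cI_X\cO_{\bar A}$ at the generic point of $c_T(u)$. The constant $1$ is an $R$-linear combination of the $(h_j/h)|_T$, so one of these has value zero. Hence we may assume that $h=h_1$. The functions $z_j:=(h_j/h_1)|_T$ satisfy $u(z_j)\ge0$, and $k(T)=k(X)(z_2,\ldots,z_c)$. The form $\theta/h_1^c$ has divisor $-\bar\Delta$ near the generic point of $c_T(u)$. Its residue along $T$ is, up to sign,
\begin{align*}
\delta^{-1/r}\sigma\wedge dz_2\wedge\cdots\wedge dz_c.
\end{align*}
By Lemma \ref{lem:gauss}, $a_u(T,\Delta_T)\ge a_{\bar u}(X,\cD_{X/A})$, with equality for the Gauss extension with weights zero. If $\bar u$ is trivial and $u$ is not, then this form generates the canonical sheaf of $X\times\bA^{c-1}$ at the generic point of the centre of $u$. That point is smooth, so $a_u(T,\Delta_T)>0$. Both assertions follow.
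\end{proof}

\begin{example}\label{exl:NS}
We illustrate the additional term with a quotient of the kind found in \cite{NS26b}. Let $o\in A$ be the quotient of $\bA^5$ by $\bZ/(3)$ with weights $(0,1,2,1,1)$, and $X$ the Cartier divisor $x_1^3+x_2^3+x_3^3=0$. Its defect is trivial. Blow up the plane $x_1=x_2=x_3=0$ in $\bA^5$. The exceptional divisor $\bP^2\times\bA^2$ has log discrepancy zero. The birational transform of the hypersurface is smooth and meets it along $C\times\bA^2$, where $C$ is the Fermat cubic. The group acts freely on $C$, hence on this transform, and $\mld_o(X)=3-1=2$. On the other hand, the lc place $S=(\bP^2\times\bA^2)/(\bZ/(3))$ has a point of type $\frac13(1,2,1,1)$ over $o$ away from its boundary. Therefore $\mld_o(A,\cI_X)\le\mld_o(S,\Delta_S)\le5/3$.
\end{example}

\section{Review of arcs and semi-continuity}\label{sec:review}
Let $V$ be a smooth variety, $J_lV$ its scheme of jets of order $l$, and $J_\infty V$ its space of arcs. A \textit{cylinder} is the inverse image in $J_\infty V$ of a constructible subset of some $J_lV$. Its codimension and its irreducible components are read from that subset. An irreducible cylinder $C$ defines a valuation $v_C$ of $k(V)$, namely the order along a general arc in $C$.

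\begin{theorem}[{\cite[Section 2]{ELM04}}]\label{thm:arcs}
The valuation $v_C$ is algebraic and $a_{v_C}(V)\le\codim C$. Every algebraic valuation $v$ of $V$ equals $v_C$ for some irreducible cylinder $C$ of codimension $a_v(V)$.
\end{theorem}

The next theorem was conjectured by Ambro \cite{A99a}. We need it without boundary but in all dimensions.

\begin{theorem}[{\cite[Theorem 1.1]{La26}, see also \cite{Li26}}]\label{thm:lsc}
For a normal $\bQ$-Gorenstein variety $Y$, the function $y\mapsto\mld_y(Y)$ on the set of closed points is lower semi-continuous.
\end{theorem}

For a proper subvariety $W$ with generic point $\eta_W$, we write $\mld_{\eta_W}$ for the infimum of the log discrepancies of divisors with centre exactly $W$. If $Y$ is lc, then $\mld_y(Y)=\mld_{\eta_W}(Y)+\dim W$ at a general closed point $y$ of $W$ by \cite[Proposition 2.1]{A99a}. Hence Theorem \ref{thm:lsc} gives
\begin{align}\label{eqn:lsc}
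\mld_{\eta_V}(Y)\le\mld_{\eta_W}(Y)+\dim W-\dim V
\end{align}
for every subvariety $V$ of $W$.

Points at which the pair is not lc are handled by the inversion of adjunction on log canonicity. It is due to Kawakita \cite{K07} for divisors, and to Hacon \cite{H14} and Fujino and Hashizume \cite{FH23} for arbitrary centres.

\begin{theorem}[{\cite[Theorem 1.1]{FH23}}]\label{thm:lc}
Let $X$ be an lc centre of a pair $(A,\Delta)$, and $x\in X$ a closed point at which $(A,\Delta)$ is not lc. Then for some lc place $S$ with centre $X$, a component of $\Delta_S$ with coefficient greater than one meets the fibre over $x$.
\end{theorem}

The reference treats divisors as boundaries, and $\bQ$-ideal sheaves are included in the usual way. Suppose that $A$ is affine, arrange that $r\ge2$, and take a general linear combination $h$ of generators of $\cJ$. The boundary
\begin{align}\label{eqn:general}
B':=B+\tfrac1r\dv h
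\end{align}
gives $\bar\Delta+\frac1rH$ on $\bar A$, where $H+\sum_iE_i$ is a reduced simple normal crossing divisor. So $(A,B')$ has the same lc locus and the same lc places as $(A,\Delta)$. These places are obtained by blowing up strata of $\sum_iE_i$, and $\Delta_S$ changes only by components with coefficient $1/r$.

\section{Specialisation of valuations}\label{sec:special}
We begin by strengthening (\ref{eqn:lsc}) so that it keeps track of the orders of functions. In the next two propositions, $Y$ is an affine normal lc variety with a form $\omega$ such that $\dv\omega=0$ on $Y$. Further, $v$ is a non-trivial algebraic valuation of $Y$, and $g_1,\ldots,g_s$ are non-zero regular functions on $Y$.

\begin{proposition}\label{prp:special}
For every subvariety $V$ of $c_Y(v)$, there exists an algebraic valuation $w$ with centre $V$ such that $w(g_i)\ge v(g_i)$ for all $i$ and
\begin{align*}
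a_w(Y)\le a_v(Y)+\dim c_Y(v)-\dim V.
\end{align*}
\end{proposition}

\begin{proof}
We may discard the $g_i$ of value zero, so $m_i:=v(g_i)\ge1$. Set $M:=\sum_im_i$ and define $H\subset Y\times\bA^M$ by
\begin{align*}
g_i=x_{i1}\cdots x_{im_i}\qquad(1\le i\le s).
\end{align*}
The projection $p\colon H\to Y$ is a base change of the flat morphism $\bA^M\to\bA^s$ given by these products. Its fibres are geometrically reduced complete intersections, and they are tori where $\prod_ig_i\neq0$. Hence $H$ is irreducible and satisfies Serre's condition $S_2$. Moreover, outside a subset of codimension at least two in $H$, the morphism $p$ is smooth and maps to the smooth locus of $Y$. Thus $H$ is normal. Where $p$ is smooth, its relative canonical sheaf is generated by $\bigwedge_i\bigwedge_{j\ge2}dx_{ij}/x_{ij}$. Therefore the form
\begin{align*}
\Omega:=\omega\wedge\bigwedge_i\bigwedge_{j\ge2}\frac{dx_{ij}}{x_{ij}}
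\end{align*}
on $k(H)=k(Y)(x_{ij}\mid j\ge2)$ has divisor zero on $H$. It follows that $H$ is $\bQ$-Gorenstein and that its log discrepancies are those of $\Omega$. By Lemma \ref{lem:gauss}(1), $H$ is lc.

Let $\tilde v$ be the Gauss extension of $v$ with all weights one. Then also $\tilde v(x_{i1})=m_i-(m_i-1)=1$. So $\tilde v$ has centre $c_Y(v)\times\{0\}$ on $H$, and $a_{\tilde v}(H)=a_v(Y)$. By (\ref{eqn:lsc}), there is a divisor $F$ over $H$ with centre $V\times\{0\}$ such that
\begin{align*}
a_F(H)\le a_v(Y)+\dim c_Y(v)-\dim V.
\end{align*}
The restriction $w$ of $\ord_F$ to $k(Y)$ has centre $V$, and $a_w(Y)\le a_F(H)$ by Lemma \ref{lem:gauss}(1). Finally $w(g_i)=\sum_j\ord_Fx_{ij}\ge m_i$.
\end{proof}

\begin{proposition}\label{prp:raise}
Let $D$ be a prime divisor on $Y$ with $rD=\dv f$ for a positive integer $r$, and let $y$ be a point of $c_Y(v)\cap D$, not necessarily closed. Then there exists an algebraic valuation $w$ with $y\in c_Y(w)$ such that
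\begin{align*}
w(g_i)\ge v(g_i)\ \text{ for all $i$},\qquad w(D)\ge v(D)+1,\qquad a_w(Y)\le a_v(Y)+1.
\end{align*}
\end{proposition}

\begin{proof}
We borrow a variety from \cite[Section 4]{GNS26}. Define $Y_0\subset Y\times\bA^2$ by $f=t^rz$. It is flat over $Y$ with generic fibre $\bG_m$, so it is a variety with function field $k(Y)(t)$. Let $Y'$ be its normalisation.

We claim that $\Omega:=\omega\wedge dt/t$ has divisor zero on $Y'$. The fibres of $Y'\to Y$ have dimension one, so it suffices to check this over $Y\setminus D$ and over the generic point of $D$. Over the former, $Y'$ is the product with $\bG_m$. Near the latter, write $f=\epsilon\xi^r$ with a unit $\epsilon$ and a local equation $\xi$ of $D$. There $Y'$ is the smooth variety $\xi=tz'$, which maps finitely and birationally to $Y_0$ by $z=\epsilon(z')^r$. The claim follows from $d\xi\wedge dt/t=dz'\wedge dt$. In particular $Y'$ is $\bQ$-Gorenstein, and it is lc by Lemma \ref{lem:gauss}(1).

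Let $v'$ be the Gauss extension of $v$ with $v'(t)=0$. Then $v'(z)=v(f)\ge0$, so $v'$ has a centre on $Y'$, and $a_{v'}(Y')=a_v(Y)$. Its centre on $Y_0$ is the closure of the subset $c_Y(v)\times\bG_m$ of $Y_0\cap(t\neq0)\cong Y\times\bG_m$. This closure contains $(y,0,0)$. Indeed, if $f$ vanishes on $c_Y(v)$, then it is $c_Y(v)\times(z=0)$. Otherwise it is the whole inverse image of $c_Y(v)$, which is irreducible since it is flat over $c_Y(v)$ with generic fibre $\bG_m$.

Take a point $y'\in c_{Y'}(v')$ over $(y,0,0)$ and an irreducible component $V$ of $c_{Y'}(v')\cap(t=0)$ through $y'$. It has codimension one in $c_{Y'}(v')$. Apply Proposition \ref{prp:special} to $v'$, $V$ and the functions $g_1,\ldots,g_s,z$. We obtain $w'$ with centre $V$ such that
\begin{align*}
w'(g_i)\ge v(g_i),\qquad w'(z)\ge v(f),\qquad a_{w'}(Y')\le a_v(Y)+1.
\end{align*}
Since $w'(t)\ge1$, we have $w'(f)\ge r+v(f)$. By Lemma \ref{lem:gauss}(1), $w:=w'|_{k(Y)}$ has the required properties.
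\end{proof}

To apply this to a divisor over $A$, we need a model on which that divisor is the whole inverse image of its centre. A closely related extraction is due to Moraga \cite{M20}.

\begin{lemma}\label{lem:model}
Let $(A,B)$ be an lc pair with $A$ affine and $B$ a divisor, and let $T$ be a prime divisor over $A$ with $a:=a_T(A,B)<1$. Then there exists a projective birational morphism $f\colon Y\to A$ from a $\bQ$-factorial klt variety with the following properties.
\begin{enumerate}
\item $T$ is a divisor on $Y$, and $f^{-1}(c_A(T))=T$ as sets.
\item The divisor $B_Y$ defined by $K_Y+B_Y=f^*(K_A+B)$ is effective.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a log resolution on which $T$ appears. Equip it with the boundary which has coefficient $1-a$ along $T$, has coefficient one along the other exceptional divisors, and agrees with $B$ elsewhere. Its log canonical divisor is $\bQ$-linearly equivalent over $A$ to an effective exceptional divisor not containing $T$. A minimal model program over $A$ contracts exactly this divisor \cite[Section 3]{B12}. We obtain a $\bQ$-factorial dlt pair $(Y_1,B_1)$, crepant to $(A,B)$, on which $T$ appears.

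We now use \cite[Theorem 1.1]{B12}. It states that if $(Y_1,B_2+G)$ is lc with effective $\bQ$-divisors $B_2$ and $G$, if $K_{Y_1}+B_2+G\sim_\bQ0$ over $A$, and if $(Y_1,B_2)$ is $\bQ$-factorial dlt, then the $(K_{Y_1}+B_2)$-minimal model program over $A$ with scaling of an ample divisor terminates. Take $G:=(1-a)T$ and $B_2:=B_1-G$. Every step is positive with respect to $T$, so $T$ is not contracted. The outcome $Y$ is $\bQ$-factorial klt and satisfies (2), and $-T$ is nef over $A$. By \cite[Lemma 3.39]{KM98}, every fibre which meets $T$ is contained in $T$.
\end{proof}

\begin{theorem}\label{thm:add}
Let $(A,\Delta)$ be an lc pair, $v$ a non-trivial algebraic valuation of $A$, and $T$ a prime divisor over $A$ with $a_T(A,\Delta)<1$. Let $x$ be a point of $c_A(v)\cap c_A(T)$, not necessarily closed, and let $\cI_1,\ldots,\cI_s$ be non-zero ideal sheaves. Then there exists an algebraic valuation $w$ with $x\in c_A(w)$ such that
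\begin{align*}
a_w(A,\Delta)\le a_v(A,\Delta)+a_T(A,\Delta),\qquad w(\cI_j)\ge v(\cI_j)+\ord_T\cI_j\ \text{ for all $j$.}
\end{align*}
\end{theorem}

\begin{proof}
We may assume that $A$ is affine. Set $a:=a_T(A,\Delta)$. Suppose first that $\Delta=B$ is a divisor. Take $f\colon Y\to A$ as in Lemma \ref{lem:model} and a point $y\in c_Y(v)$ over $x$. Then $y\in T$. Fix finitely many non-zero generators $g$ of each $\cI_j$, and write
\begin{align*}
B_Y=(1-a)T+G_0,\qquad\dv_Yg=(\ord_Tg)T+G_g
\end{align*}
with $G_0$ and $G_g$ effective. On an affine neighbourhood of $y$, some positive multiples of $K_Y$, $T$, $G_0$ and all the $G_g$ are principal. Proposition \ref{prp:raise} provides $w$ with $y\in c_Y(w)$ such that
\begin{gather*}
w(G_0)\ge v(G_0),\qquad w(G_g)\ge v(G_g),\\
w(T)\ge v(T)+1,\qquad a_w(Y)\le a_v(Y)+1.
\end{gather*}
Hence $w(g)\ge v(g)+\ord_Tg$ for every generator $g$, and
\begin{align*}
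a_w(A,B)=a_w(Y)-w(B_Y)\le a_v(Y)+1-v(B_Y)-(1-a)=a_v(A,B)+a.
\end{align*}

In general, take a log resolution of $(A,\Delta)$ and of all the $\cI_j$ such that $T$ and the divisor defining $v$ are among the $E_i$. Let $B'$ be as in (\ref{eqn:general}). The pair $(A,B')$ is lc and gives $v$ and $T$ the same log discrepancies as $(A,\Delta)$ does. The first case provides a valuation $w'$ for $(A,B')$. Let $w$ be its monomial part with respect to $\sum_iE_i$. Then $c_A(w)\supset c_A(w')$, $w(\cI_j)=w'(\cI_j)$, and $a_w(A,\Delta)=\sum_ia_iw'(E_i)\le a_{w'}(A,B')$.
\end{proof}

We note a consequence. Koll\'ar \cite{Ko14} proved it when the whole right-hand side is less than one.

\begin{corollary}
Let $(A,\Delta)$ be an lc pair and let $V$, $X$ be proper subvarieties with $\mld_{\eta_X}(A,\Delta)<1$. Then every irreducible component $W$ of $V\cap X$ satisfies
\begin{align*}
\mld_{\eta_W}(A,\Delta)\le\mld_{\eta_V}(A,\Delta)+\mld_{\eta_X}(A,\Delta).
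\end{align*}
\end{corollary}

\begin{proof}
Apply Theorem \ref{thm:add} to divisors computing the two terms on the right, to the point $\eta_W$ and to the ideal sheaves $\cI_V$, $\cI_X$. The centre of $w$ contains $W$ and lies in $V\cap X$, so it equals $W$.
\end{proof}

\section{Comparison of log discrepancies}\label{sec:comparison}
We prove Theorem \ref{thm:main}. Its first assertion applied to $\cI_Z$ shows that $c_A(u)\subset Z$ whenever $c_A(v)\subset Z$. Together with Lemma \ref{lem:easy} this gives (\ref{eqn:main}). So it remains to construct $S$ and $u$. We may assume that $v=q\ord_E$ is non-trivial. Fix a closed point $x\in c_A(v)\cap X$.

Suppose first that $(A,\Delta)$ is not lc at $x$. Take $S$ as in Theorem \ref{thm:lc}, and a closed point over $x$ on a component $F$ of $\Delta_S$ with coefficient greater than one. At this point choose coordinates adapted to $\Delta_S$. The monomial valuation $u_0$ with large weight on $F$ and weight one on the other coordinates has $a_{u_0}(S,\Delta_S)<0$ and $c_A(u_0)=x$. In particular $u_0(\cI\cO_S)\ge\ord_x\cI$ for the $\fm_x$-adic order $\ord_x$. Take a closed point $e\in E$ over $x$ on a resolution. By Izumi's theorem \cite{R89}, there is a constant $N$ such that $v(\cI)\le q\ord_e\cI\le N\ord_x\cI$ for all $\cI$. Hence a large multiple $u$ of $u_0$ has the required properties.

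From now on we shrink $A$ about $x$ and assume that $(A,\Delta)$ is lc. For $m\ge1$, let $\cI_m$ be the ideal sheaf of functions $g$ with $v(g)\ge m$. Every $\cI$ with $v(\cI)\ge m$ lies in $\cI_m$, so the condition on $u$ to be achieved is that $u(\cI_m\cO_S)\ge m$ for all $m$.

Let $T$ be an lc place with centre $X$. For each $n$, apply Theorem \ref{thm:add} successively $n$ times, with $T$, $x$ and the ideal sheaves $\cI_X,\cI_1,\ldots,\cI_n$. We obtain an algebraic valuation $w_n$ such that
\begin{align}\label{eqn:wn}
a_{w_n}(A,\Delta)\le a_v(A,\Delta),\qquad w_n(\cI_X)\ge n,\qquad w_n(\cI_m)\ge m\ \text{ for $m\le n$}.
\end{align}

Fix a log resolution $\pi\colon\bar A\to A$ of $(A,\Delta)$ and $\cI_X$, with notation as in Section \ref{sec:places}. All the $a_i$ are non-negative. After passing to a subsequence, there is a set $I$ of indices such that $w_n(E_i)$ is positive and tends to infinity for $i\in I$, while $w_n(E_i)$ is a constant $\nu_i$ for $i\notin I$. By (\ref{eqn:snc}) and the first inequality in (\ref{eqn:wn}), $a_i=0$ for $i\in I$. By the second inequality, $\pi(E_i)\subset X$ for some $i\in I$. Passing to a further subsequence, we may assume that all the $c_{\bar A}(w_n)$ lie in one irreducible component $V$ of $\bigcap_{i\in I}E_i$. The variety $V$ is smooth, $\pi(V)\subset X$, and $V\not\subset E_i$ for $i\notin I$. Set
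\begin{align*}
\Delta_V:=\sum_{i\notin I}(1-a_i)E_i|_V,\qquad b:=a_v(A,\Delta)+\sum_{i\notin I}(1-a_i)\nu_i.
\end{align*}
Then (\ref{eqn:snc}) and (\ref{eqn:wn}) give
\begin{align}\label{eqn:bound}
a_{w_n}(\bar A)\le b+\sum_{i\in I}w_n(E_i).
\end{align}
For $M\ge0$, let $\Gamma_M\subset J_\infty V$ be the cylinder of arcs which have order exactly $\nu_i$ along $E_i|_V$ for all $i\notin I$, and order at least $m$ along $\cI_m\cO_V$ for all $1\le m\le M$.

\begin{lemma}\label{lem:codim}
$\Gamma_M$ is non-empty and has codimension at most $b$.
\end{lemma}

\begin{proof}
Fix $l$ greater than $M$ and all the $\nu_i$. The conditions defining $\Gamma_M$ cut out a constructible subset $\Gamma$ of $J_lV\subset J_l\bar A$. Take $n\ge M$ in our subsequence such that $w_n(E_i)>l$ for all $i\in I$. Let $C\subset J_\infty\bar A$ be the cylinder of arcs whose jet of order $l$ lies in $\Gamma$ and whose order along $E_i$ is at least $w_n(E_i)$ for all $i\in I$.

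By Theorem \ref{thm:arcs}, $w_n$ is defined by an irreducible cylinder of codimension $a_{w_n}(\bar A)$. A general arc in it has origin in $V$, and has the same orders as $w_n$ along the $E_i$ and along $\cI_1,\ldots,\cI_M$. Such an arc belongs to $C$. Hence $\Gamma\neq\emptyset$ and $\codim C\le a_{w_n}(\bar A)$.

On the other hand, the equations of the $E_i$ for $i\in I$ are part of a system of local coordinates, and they define $V$. Therefore
\begin{align*}
\codim C&=\codim\Gamma_M+(l+1)|I|+\sum_{i\in I}(w_n(E_i)-l-1)\\
&=\codim\Gamma_M+\sum_{i\in I}w_n(E_i).
\end{align*}
The lemma follows from (\ref{eqn:bound}).
\end{proof}

\begin{lemma}\label{lem:limit}
There exists an algebraic valuation $\bar u$ of $V$ such that $a_{\bar u}(V,\Delta_V)\le a_v(A,\Delta)$ and $\bar u(\cI_m\cO_V)\ge m$ for all $m$.
\end{lemma}

\begin{proof}
The $\Gamma_M$ form a decreasing sequence of closed subsets of $\Gamma_0$. By Lemma \ref{lem:codim} their codimension is eventually constant. From then on, every component of $\Gamma_{M+1}$ of this codimension is a component of $\Gamma_M$. There are finitely many such components, so one of them, say $C$, lies in every $\Gamma_M$. Set $\bar u:=v_C$. Then $\bar u(\cI_m\cO_V)\ge m$ for all $m$, and $\bar u(E_i|_V)=\nu_i$ for $i\notin I$. By Theorem \ref{thm:arcs},
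\begin{align*}
a_{\bar u}(V,\Delta_V)\le b-\sum_{i\notin I}(1-a_i)\nu_i=a_v(A,\Delta).
\end{align*}
\end{proof}

Let $S$ be the exceptional divisor of the blow-up of $\bar A$ along $V$, or $S:=V$ if $|I|=1$. It has log discrepancy $\sum_{i\in I}a_i=0$ and centre $\pi(V)\subset X$. Locally over $V$ it is $V\times\bP^{|I|-1}$, and $\Delta_S$ is the sum of the pull-back of $\Delta_V$ and the toric boundary of $\bP^{|I|-1}$. Let $u$ be the Gauss extension with weights zero of the valuation $\bar u$ in Lemma \ref{lem:limit}. Then $u(\cI_m\cO_S)=\bar u(\cI_m\cO_V)\ge m$ for all $m$, and Lemma \ref{lem:gauss}(2) gives
\begin{align*}
a_u(S,\Delta_S)=a_{\bar u}(V,\Delta_V)\le a_v(A,\Delta).
\end{align*}
This proves Theorem \ref{thm:main}.

\begin{proof}[Proof of Corollary \ref{cor:defect}]
Let $T$ be the lc place in Proposition \ref{prp:defect}, and let $x$ be a closed point at which $(X,\cD_{X/A})$ is klt. On any log resolution on which $T$ appears, $T$ meets no other $E_i$ with $a_i\le0$ over $x$, by that proposition. The intersection of $\pi^{-1}(x)$ with $\bigcup_{a_i\le0}E_i$ is connected by \cite[Theorem 5.48]{KM98}, applied to the boundary (\ref{eqn:general}). Hence $T$ is the only lc place whose centre contains $x$. In other words, every lc place $S\neq T$ centred in $X$ is centred in the non-klt locus of $(X,\cD_{X/A})$. The first assertion now follows from (\ref{eqn:main}) and Proposition \ref{prp:defect}.

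For the second assertion, we have to show that $\mld_Z(X,\cD_{X/A})\le a_v(A,\cI_X^c)$ whenever $c_A(v)\subset Z$. If $c_A(v)$ meets the smooth locus of $A$, this follows from (\ref{eqn:smooth}) on that locus. Otherwise $c_A(v)\subset Z\cap\Sing A$. Take $S$ and $u$ as in Theorem \ref{thm:main}. Since $c_A(u)\subset c_A(v)$, the centre of $S$ contains a point at which $(X,\cD_{X/A})$ is klt. Thus $S=T$, and Proposition \ref{prp:defect} gives the inequality.
\end{proof}

\begin{remark}
Let $(A,\Delta)$ be lc and let $X$ be a minimal lc centre. In the adjunction of \cite{H14} and \cite{FH23}, the log discrepancy of a prime divisor $P$ over $X$ is the infimum of $a_u(S,\Delta_S)/q$, taken over the lc places $S$ with centre $X$ and the $u$ with $u|_{k(X)}=q\ord_P$, $q\ge1$. The place $S$ in Theorem \ref{thm:main} has centre exactly $X$ by minimality. Hence, for a closed proper subset $Z$ of $X$, the minimal log discrepancy of $X$ over $Z$ in this sense is at most $\mld_Z(A,\Delta)$. Thus the inequality which fails for the non-minimal centre in Example \ref{exl:NS} holds for every minimal centre.
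\end{remark}

\begin{thebibliography}{EMY03}
\bibitem[A99a]{A99a} F. Ambro, \textit{On minimal log discrepancies}, Math. Res. Lett. \textbf{6} (1999), 573--580.
\bibitem[A99b]{A99b} F. Ambro, \textit{The adjunction conjecture and its applications}, arXiv:math/9903060.
\bibitem[B12]{B12} C. Birkar, \textit{Existence of log canonical flips and a special LMMP}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{115} (2012), 325--368.
\bibitem[ELM04]{ELM04} L. Ein, R. Lazarsfeld and M. Musta\c{t}\u{a}, \textit{Contact loci in arc spaces}, Compos. Math. \textbf{140} (2004), 1229--1244.
\bibitem[EM04]{EM04} L. Ein and M. Musta\c{t}\u{a}, \textit{Inversion of adjunction for local complete intersection varieties}, Amer. J. Math. \textbf{126} (2004), 1355--1365.
\bibitem[EM09]{EM09} L. Ein and M. Musta\c{t}\u{a}, \textit{Jet schemes and singularities}, Proc. Sympos. Pure Math. \textbf{80}, Part 2 (2009), 505--546.
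\bibitem[EMY03]{EMY03} L. Ein, M. Musta\c{t}\u{a} and T. Yasuda, \textit{Jet schemes, log discrepancies and inversion of adjunction}, Invent. Math. \textbf{153} (2003), 519--535.
\bibitem[FD14]{FD14} T. de Fernex and R. Docampo, \textit{Jacobian discrepancies and rational singularities}, J. Eur. Math. Soc. \textbf{16} (2014), 165--199.
\bibitem[FH23]{FH23} O. Fujino and K. Hashizume, \textit{Adjunction and inversion of adjunction}, Nagoya Math. J. \textbf{249} (2023), 119--147.
\bibitem[GNS26]{GNS26} Y. Gongyo, Y. Nakamura and K. Shibata, \textit{Lower semi-continuity of minimal log discrepancies implies precise inversion of adjunction for dlt pairs}, arXiv:2612.20564.
\bibitem[H14]{H14} C. D. Hacon, \textit{On the log canonical inversion of adjunction}, Proc. Edinb. Math. Soc. \textbf{57} (2014), 139--143.
\bibitem[I13]{I13} S. Ishii, \textit{Mather discrepancy and the arc spaces}, Ann. Inst. Fourier \textbf{63} (2013), 89--111.
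\bibitem[K07]{K07} M. Kawakita, \textit{Inversion of adjunction on log canonicity}, Invent. Math. \textbf{167} (2007), 129--133.
\bibitem[K08]{K08} M. Kawakita, \textit{On a comparison of minimal log discrepancies in terms of motivic integration}, J. Reine Angew. Math. \textbf{620} (2008), 55--65.
\bibitem[Ko14]{Ko14} J. Koll\'ar, \textit{Semi-normal log centres and deformations of pairs}, Proc. Edinb. Math. Soc. \textbf{57} (2014), 191--199.
\bibitem[KM98]{KM98} J. Koll\'ar and S. Mori, \textit{Birational geometry of algebraic varieties}, Cambridge Tracts in Math. \textbf{134}, Cambridge Univ. Press, 1998.
\bibitem[La26]{La26} A. Landi, \textit{Minimal log discrepancies are lower semicontinuous and bounded}, arXiv:2611.30971.
\bibitem[Li26]{Li26} J. Liu, \textit{Lower semicontinuity of minimal log discrepancies}, preprint, December 2026, as cited in \cite{GNS26}.
\bibitem[M20]{M20} J. Moraga, \textit{Extracting non-canonical places}, Adv. Math. \textbf{375} (2020), arXiv:1911.00991.
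\bibitem[NS22]{NS22} Y. Nakamura and K. Shibata, \textit{Inversion of adjunction for quotient singularities}, Algebr. Geom. \textbf{9} (2022), 214--251.
\bibitem[NS26a]{NS26a} Y. Nakamura and K. Shibata, \textit{Inversion of adjunction for quotient singularities III: semi-invariant case}, J. Lond. Math. Soc. (2) \textbf{113} (2026), e70545.
\bibitem[NS26b]{NS26b} Y. Nakamura and K. Shibata, \textit{A counterexample to the PIA conjecture for minimal log discrepancies}, Duke Math. J. \textbf{175} (2026), 1715--1736.
\bibitem[NS26c]{NS26c} Y. Nakamura and K. Shibata, \textit{Precise inversion of adjunction in dimension four}, arXiv:2611.38971.
\bibitem[R89]{R89} D. Rees, \textit{Izumi's theorem}, Commutative algebra, Math. Sci. Res. Inst. Publ. \textbf{15}, Springer, 1989, 407--416.
\end{thebibliography}

\end{document}
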